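\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\diag}{\operatorname{diag}}

\title{\textbf{Maximal functions associated with nonisotropic dilations of analytic hypersurfaces}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study maximal averages over the dilates of a hypersurface in $\R^n$ under $\delta_t(x)=(t^{a_1}x_1,\dots,t^{a_n}x_n)$. W.~Li obtained $L^p$-estimates for several model families in $\R^2$ and $\R^3$. We decide $L^p$-boundedness for every real-analytic surface in $\R^3$, all $a_j>0$ and all $p>2$. It holds exactly when the surface lies outside an explicit exceptional class and satisfies an integrability condition with respect to the planes that are moved parallel to themselves. In the plane we obtain the answer for all $p>1$. In every dimension, the same criterion holds at points whose tangent plane is not moved in this way, and at all points if $p>2n-2$. For isotropic dilations the criterion is the Iosevich--Sawyer conjecture. We prove this conjecture for analytic hypersurfaces when $p>n$, using a recent estimate of Gan, Oh and Shin. We disprove it in every dimension $n\ge6$, for exponents $p=n-2+O(1/n)$.
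\end{abstract}

\tableofcontents

\section{Introduction.}

Let $S\subset\R^n$ be a smooth hypersurface with surface measure $d\sigma$, and let $0\le\eta\in C_0^\infty(S)$. Fix $a_1,\dots,a_n>0$, put $A=\diag(a_1,\dots,a_n)$ and $\delta_t=t^A$, and define
\[
T_tf(y)=\int_S f(y-\delta_tx)\eta(x)\,d\sigma(x),\qquad \M f(y)=\sup_{t>0}|T_tf(y)|.
\]

For isotropic dilations ($a_1=\dots=a_n$) the theory begins with the spherical maximal theorems of Stein \cite{St76} and Bourgain \cite{Bo}. Mockenhaupt, Seeger and Sogge \cite{MSS} proved local smoothing estimates under the cinematic curvature condition. Sogge \cite{So} obtained boundedness for $p>2$ when one principal curvature is nonzero, and Iosevich \cite{I} treated plane curves of finite type. Iosevich and Sawyer \cite{IS} conjectured that, for $p>2$, $\M$ is bounded on $L^p$ if and only if $\dist(\cdot,H)^{-1/p}$ is locally integrable on $S$ for every hyperplane $H$ that misses the origin. They proved this for convex hypersurfaces of finite line type. Ikromov, Kempe and M\"uller \cite{IKM} proved it for analytic surfaces in $\R^3$ whose tangent planes miss the origin; see also Greenblatt \cite{G1}. Zimmermann \cite{Z} showed that $p>2$ suffices for small pieces of analytic surfaces in $\R^3$ at the origin. Partial results in higher dimensions are in \cite{G2,IT,Oh}, and recent work on $p\le2$ in $\R^3$ is in \cite{BIM,BLMW}.

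Less is known for nonisotropic dilations. Greenleaf \cite{Gr} assumed two nonzero principal curvatures. Iosevich and Sawyer \cite{IS} considered graphs of certain mixed homogeneous functions when $a_1=\dots=a_{n-1}\ne a_n$. The work closest to ours is that of Li \cite{Li}, who treated model curves and surfaces whose cinematic curvature may degenerate. Li and Wang \cite{LW} later proved $L^p\to L^q$ estimates for such models. Here we treat all analytic hypersurfaces, with the help of the following notions.

\begin{dfn}
A connected hypersurface $S$ is \emph{invariant} if $Ax\in T_xS$ for all $x\in S$. It is a \emph{cylinder} if all its tangent spaces contain a fixed subspace $W$ of dimension $n-2$; every plane curve is a cylinder. It is \emph{exceptional} if it is not invariant, and it either lies in a hyperplane or is a translate of an invariant cylinder. An affine hyperplane is \emph{drifting} if it misses the origin and its normal is an eigenvector of $A$. Equivalently, its dilates are distinct and parallel.
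\end{dfn}

We say that $\M$ is \emph{$L^p$-bounded at $x^0\in S$} if $\|\M f\|_p\le C\|f\|_p$ for $f\in C_0^\infty$ whenever $\eta$ is supported close enough to $x^0$. If this fails, then by positivity $\M$ is unbounded for every $\eta$ with $\eta(x^0)>0$. Global statements follow by a partition of unity.

Let $H_0=x^0+T_{x^0}S$. The \emph{height} $h$ of $S$ at $x^0$ is the infimum of the $p$ for which $\dist(\cdot,H_0)^{-1/p}$ is integrable on $S$ near $x^0$. Our criterion is
\begin{equation}\tag{$I_p$}
\dist(\cdot,H)^{-1/p}\ \text{is integrable on $S$ near $x^0$, for every drifting hyperplane $H$.}
\end{equation}
For $p>1$ this is automatic unless $H_0$ is drifting. In that case, for analytic $S$, it says that $p>h$.

\subsection{The problem and the main theorem in the plane.}

Li proved that $\M$ is bounded for $p>2$ for the curves $(x,x^d\phi(x))$ and the dilations $(tx_1,t^dx_2)$, where $\phi(0)\ne0$ and $\phi-\phi(0)$ vanishes to finite order. For analytic curves and arbitrary dilations there is a complete answer.

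\begin{thm}\label{plane}
Let $S\subset\R^2$ be a connected analytic curve, $x^0\in S$ and $1<p<\infty$. If $S$ is invariant, then $\M$ is $L^p$-bounded at $x^0$. If $S$ is exceptional, it is not. In the remaining case, $\M$ is $L^p$-bounded at $x^0$ if and only if $p>2$ and, when $H_0$ is drifting, $p$ exceeds the order of contact of $S$ with $H_0$.
\end{thm}

For example, the parabolas $x_2=1+x_1^2$ and $x_2=2x_1+x_1^2$ are exceptional for the dilations $(tx_1,t^2x_2)$. So neither curvature nor passing through the origin guarantees a bound.

\subsection{The problem and the main theorems in $\R^3$.}

\begin{thm}\label{space}
Let $S\subset\R^3$ be a connected analytic surface, $x^0\in S$ and $2<p<\infty$. For any $a_1,a_2,a_3>0$, the operator $\M$ is $L^p$-bounded at $x^0$ if and only if $S$ is not exceptional and $(I_p)$ holds.
\end{thm}

Thus a non-exceptional surface gives boundedness for all $p>2$, except at points with a drifting tangent plane. At those points the additional condition is $p>h$.

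The theorems of \cite{Li} concern smooth surfaces, so we also state a smooth version, valid in every dimension. Choose any linear coordinates $x=(x',x_n)$ in which $S$ is near $x^0$ the graph $\gamma(x')=(x',\Phi(x'))$. Put
\begin{equation}\label{VD}
V=(A\gamma)_n-\nabla\Phi\cdot(A\gamma)',\qquad
D=\partial_1^2\Phi\,\partial_1^2V-\partial_1^3\Phi\,\partial_1V .
\end{equation}
Here $V$ is the vertical velocity of $\delta_tS$ at $t=1$, and $D$ is the cinematic curvature of the sections parallel to the $(x_1,x_n)$-plane. We say that $S$ has \emph{finite cinematic type} at $x^0$ if, in some such coordinates, $D$ does not vanish to infinite order at $x^0$. There is then a least $d\ge2$ such that some derivative of $\Phi$ of order $d$ is nonzero at $x^0$.

\begin{thm}\label{smooth}
Let $S\subset\R^n$ be smooth and of finite cinematic type at $x^0$. Then $\M$ is $L^p$-bounded at $x^0$, with a neighborhood independent of $p$,
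\begin{enumerate}
\item[(a)] for $p>2$, if the normal at $x^0$ is not an eigenvector of $A$;
\item[(b)] for $p>d-\theta(d-2)$, if $0\le\theta\le1$ and $|V|\lesssim|\nabla^2\Phi|^\theta$ near $x^0$.
\end{enumerate}
\end{thm}

\begin{rem}
This contains all the boundedness assertions in the main theorems of \cite{Li}. Form $D$ with $\partial_2$. If $\partial_2\Phi(0)=0$, then $D(0)=(a_3-2a_2)\partial_2^2\Phi(0)^2$. Next let $\Phi=c+x_2^d\phi(x_1,x_2)$ with $\phi(0)\neq0$. Suppose that $a_3\ne da_2$, or that $\phi(0,\cdot)-\phi(0)$ vanishes to finite order. On $x_1=0$ we have $V-a_3c=\alpha x_2^k+\cdots$ with $\alpha\neq0$ and $k\ge d$, so
\[
D=\alpha\phi(0)d(d-1)k(k-d+1)x_2^{d+k-4}+\cdots .
\]
Take $\theta=1$ if $c=0$ and $\theta=0$ otherwise. This gives $p>2$ and $p>d$ respectively. Plane curves are handled in the same way.

The finite type hypothesis cannot be dropped. Let $\chi\in C_0^\infty(3/4,3/2)$ equal $1$ near $1$. The curve $x_2=x_1^d+\sum_{k\ge1}e^{-2^k}\chi(2^kx_1)$ contains exceptional arcs for $(tx_1,t^dx_2)$ arbitrarily close to $0$. So $\M$ is $L^p$-bounded at $0$ for no finite $p$.
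\end{rem}

\subsection{The problem and the main theorems in higher dimensions.}

It is natural to ask whether Theorem \ref{space} holds in every dimension. Much of it does.

\begin{thm}\label{general}
Let $S\subset\R^n$ be a connected analytic hypersurface, $x^0\in S$ and $2<p<\infty$. If $\M$ is $L^p$-bounded at $x^0$, then $S$ is not exceptional and $(I_p)$ holds. The converse holds in each of the following cases:
\begin{enumerate}
\item[(i)] $H_0$ is not drifting, or some principal curvature at $x^0$ is nonzero;
\item[(ii)] $n\le3$;
\item[(iii)] $a_1=\dots=a_{n-1}\ne a_n$ and $H_0$ is parallel to $\{x_n=0\}$;
\item[(iv)] $p>2n-2$;
\item[(v)] $a_1=\dots=a_n$ and $p>n$.
\end{enumerate}
\end{thm}

Case (i) extends Zimmermann's theorem to all dimensions, and to all points whose tangent plane contains the origin. Case (iii) removes the homogeneity assumptions from the nonisotropic theorem of \cite{IS}, for analytic graphs. Case (v) proves the Iosevich--Sawyer conjecture for analytic hypersurfaces when $p>n$. It is the only case that uses the preprint \cite{GOS}. Without a restriction on $p$, the conjecture is false.

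\begin{thm}\label{counter}
Let $n\ge6$, $a_1=\dots=a_n=1$ and $N=2\lfloor n(n-4)/4\rfloor$. Let $S$ be the graph
\[
x_n=1+\Big(\sum_{j=2}^{n-1}(x_j-x_1^j)^2-x_1^{2n}\Big)^N+x_1^{2nN}
\]
over a small ball centered at $0$, and let $x^0=(0,\dots,0,1)$. Then
\[
2<h=\frac{2nN}{(n-1)^2}<p^*:=\frac{2nN+1}{(n-1)^2+1/n+1/N}.
\]
If $h<p<p^*$, then $\dist(\cdot,H)^{-1/p}\in L^1_{\rm loc}(S)$ for every hyperplane $H$, but $\M$ is not $L^p$-bounded at $x^0$.
\end{thm}

For $n=6$ we have $h=72/25$ and $p^*=219/76$. In general $h=n-2+O(1/n)$, so the threshold $n$ in (v) is optimal up to an additive constant.

\begin{rem}
We leave open whether the criterion holds in the remaining cases when $n=4,5$. We do not determine the exact exponent in the remaining cases when $n\ge6$, nor the range $p\le2$ when $n\ge3$. Theorem \ref{counter} does not contradict the other conjecture of \cite{IS}, which is phrased in terms of Fourier decay.
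\end{rem}

\subsection{Organization of the article.}

Section 2 reduces the problem to functions of frequency $\lambda$ and states the results we quote. In Section 3 we prove a weak local smoothing estimate for plane curves, with a polynomial loss in the cinematic curvature. Section 4 uses it to turn a maximal bound with a loss $\lambda^\epsilon$ into one with a gain. There we also prove Theorem \ref{smooth} and identify the analytic hypersurfaces of finite cinematic type. Section 5 proves the sufficiency part of Theorem \ref{general}, and Section 6 proves Theorem \ref{counter}. The necessary conditions are in the Appendix. Theorem \ref{space} is case (ii) of Theorem \ref{general}. Theorem \ref{plane} follows from that case, Lemma \ref{inv} and Proposition \ref{nec}.

Several devices are borrowed. Freezing variables to reach plane curves is used in \cite{So,Li}. Deriving local smoothing from decoupling is due to Wolff \cite{W}, and approximation by quadratic cones to Pramanik and Seeger \cite{PS}. Removing a neighborhood of the degenerate set and interpolating goes back to Sogge and Stein \cite{SS}; compare \cite{Oh}. The gain from averaging in $t$ was found in \cite{IS}. Greenblatt \cite{G2} used resolution of singularities to bound Fourier transforms in terms of the height. The sphere of degenerate critical points in Theorem \ref{counter} is inspired by Varchenko's example \cite{V}.

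\textbf{Conventions}: $X\lesssim Y$ means $X\le CY$, with $C$ independent of $f$, $\lambda$ and the parameters of our decompositions. $X\approx Y$ means $X\lesssim Y\lesssim X$. A bound containing $\epsilon$ is asserted for every $\epsilon>0$. We fix $\chi\in C_0^\infty(-2,2)$ with $0\le\chi\le1$ and $\chi=1$ on $[-1,1]$. A \emph{unit} is a nonvanishing analytic function. We regard functions of $x'$ also as functions on $S$.

\section{Background and auxiliary results.}

\subsection{Reduction to a single frequency.}

Let $\beta$ be smooth and supported in $\{1/2\le|\xi|\le2\}$, with $\sum_j\beta(2^{-j}\xi)=1$ for $\xi\neq0$. For $\lambda=2^j\ge2$, let $P_\lambda$ have multiplier $\beta(\xi/\lambda)$. Let $\zeta\in C_0^\infty(1/2,2)$ equal $1$ near $1$. The supports of $\eta$ and $\zeta$ will be taken small. Write $\N_p=\N_p(\lambda)$ for the $L^p$ operator norm of
\[
f\mapsto\sup_t|\zeta(t)T_tP_\lambda f| .
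\]
We use the same notation for other families of convolution operators. After linearizing the supremum, these norms can be interpolated.

Let $\Pi_\nu$ be $R$ multiplier operators with boundedly overlapping symbols and with kernels uniformly bounded in $L^1$. Interpolation between $p=2$ and $p=\infty$ gives
\begin{equation}\label{orth}
\sum_\nu\|\Pi_\nu f\|_p^p\lesssim\|f\|_p^p,\qquad
\Big\|\sum_\nu\Pi_\nu f_\nu\Big\|_p\lesssim R^{1-2/p}\Big(\sum_\nu\|f_\nu\|_p^p\Big)^{1/p}.
\end{equation}

\begin{lem}\label{global}
If $2\le p<\infty$ and $\N_p(\lambda)\lesssim\lambda^{-\varsigma}$ for some $\varsigma>0$, then $\M$ is bounded on $L^p$.
\end{lem}

\begin{proof}
Choose $t_1>1$ with $\zeta=1$ on $[1,t_1]$. Let $P_{j,k}$ have multiplier $\beta(2^{-j}\delta_{t_1^k}\xi)$. For $t_1^k\le t\le t_1^{k+1}$, decompose $f=\sum_jP_{j,k}f$. The terms $j\le0$ together are dominated by the nonisotropic Hardy--Littlewood maximal function. For $j\geq1$, scaling gives
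\[
\Big\|\sup_k\sup_{t_1^k\le t\le t_1^{k+1}}|T_tP_{j,k}f|\Big\|_p^p
\le\N_p(2^j)^p\sum_k\|\widetilde P_{j,k}f\|_p^p\lesssim2^{-j\varsigma p}\|f\|_p^p .
\]
Here $\widetilde P_{j,k}$ is an enlarged version of $P_{j,k}$, and we used \eqref{orth}. Now sum over $j$.
\end{proof}

For $F$ compactly supported in $t$ we have
\begin{equation}\label{sob}
\sup_t|F|^p\le p\int|F|^{p-1}|\partial_tF|\,dt .
\end{equation}
Hence, by Plancherel's theorem, a family with multipliers $m(\xi,t)$ satisfies both
\begin{align}
\N_2^2&\lesssim\sup_\xi\|m(\xi,\cdot)\|_2\ \sup_\xi\|\partial_tm(\xi,\cdot)\|_2,\label{La}\\
\N_2^2&\lesssim\int\sup_\xi|m(\xi,t)|\ \sup_\xi|\partial_tm(\xi,t)|\,dt,\label{Lb}
\end{align}
where $\xi/\lambda$ ranges over the support of $\beta$.

The operator $T_t$ is conjugate to $T_1$ by a dilation. Also, $\partial_tT_tf$ is a combination of the averages of $\partial_jf$ with densities $x_j\eta$. So \eqref{sob} gives the following.

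\begin{lem}\label{fixed}
Suppose that, for all densities with small support, $\|T_1f\|_p\lesssim\lambda^{-1/p+\epsilon}\|f\|_p$ whenever $\hat f$ is supported where $|\xi|\approx\lambda$. Then $\N_p\lesssim\lambda^\epsilon$.
\end{lem}

In graph coordinates, $\delta_tS$ is for $t$ near $1$ the graph of a function $\Phi(x',t)$, and $\partial_t\Phi(x',1)=V(x')$. Thus $\zeta(t)T_tf=T[c^0]f(\cdot,t)$ for some $c^0\in C_0^\infty$, where
\[
T[c]f(y,t)=\int f(y'-x',y_n-\Phi(x',t))c(x',t)\,dx' .
\]
Denote the multiplier of this family by $m[c]$ and its maximal norm by $\N_p[c]$. Then
\begin{equation}\label{basic}
\partial_tm[c]=m[\partial_tc]-i\xi_nm[\Phi_tc],\qquad \N_\infty[c]\lesssim\sup_t\int|c(x',t)|\,dx' .
\end{equation}
Where $|\xi_n|$ is much smaller than $|\xi'|$, the function $m[c^0]$ and its derivatives decay rapidly. This region contributes $O(\lambda^{-1})$ to every $\N_p$. So in any graph coordinates we may modify $\beta$ and assume that $|\xi_n|\approx\lambda$.

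\subsection{Results from the literature.}

We use van der Corput's lemma and H\"ormander's $L^2$ theorem for oscillatory integrals \cite[Chapters VIII and IX]{St}, together with the following results.

\smallskip
\textbf{(A)} Cone decoupling, from \cite[Theorem 1.2]{BD} and H\"older's inequality. Suppose that, for $|j|\le K$, $\widehat{G_j}$ is supported in
\[
\{\xi\in\R^3:\ |\xi_2|\approx1,\ |\xi_1/\xi_2-j/K|\le K^{-1},\ |\xi_3/\xi_2-(\xi_1/\xi_2)^2|\le K^{-2}\}.
\]
Then $\|\sum G_j\|_6\lesssim K^{1/3+\epsilon}(\sum\|G_j\|_6^6)^{1/6}$.

\smallskip
\textbf{(B)} \cite[Theorem 1.2]{G1}. Let $S\subset\R^3$ be analytic and not contained in a plane, and let the density be supported close enough to $x^0$. Then $T_1$ maps $L^p$ to the Sobolev space $L^p_\alpha$ for $0<\alpha<\min\{1/p,1-1/p,1/h\}$.

\smallskip
Call a smooth curve $\Gamma$ in $\R^n$ \emph{nondegenerate} if $\det(\Gamma',\dots,\Gamma^{(n)})\ne0$. For a smooth cutoff $\psi$, put $\mathcal A_tf(y)=\int f(y-t\Gamma(\rho))\psi(\rho)\,d\rho$.

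\smallskip
\textbf{(C)} \cite[Theorem 1.1, and its quantitative form in Section 4]{KLO}. If $\Gamma$ is nondegenerate, $n\geq3$ and $2n-2<p<\infty$, then $\mathcal A_1$ maps $L^p$ to $L^p_{1/p}$. The norm is controlled by finitely many derivatives of $\Gamma$ and $\psi$ and a lower bound for the determinant.

\smallskip
\textbf{(D)} \cite[Theorem 2.2]{GOS}. Let $\Gamma$ be nondegenerate, $n<p<\infty$ and $C_0\geq1$. There is $\varsigma>0$ with the following property. Let $k\ge0$ and $E\subset\R^n\times[1,2]$. Suppose that the part of $E$ in any ball of radius $r\ge2^{-k}$ is covered by $C_0(2^kr)^n$ balls of radius $2^{-k}$. If $\hat f$ is supported in $\{2^{k-1}\le|\xi|\le2^{k+1}\}$, then $\|\mathcal A_tf\|_{L^p(E)}\lesssim2^{-k(1/p+\varsigma)}\|f\|_p$.

\smallskip
\textbf{(E)} Facts on real-analytic functions \cite{BM,H}.
\begin{enumerate}
\item[(E1)] \L ojasiewicz's inequality: $|g|\lesssim|\nabla g|$ near a zero of $g$.
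\item[(E2)] In an analytic family of functions on a compact interval, with parameters in a compact analytic manifold or box, the number of sign changes is uniformly bounded.
\item[(E3)] Resolution of singularities: given finitely many nonzero analytic germs, there is a proper analytic map onto a neighborhood of the point, which is a diffeomorphism off null sets, with the following property. In suitable coordinates centered at any point of its domain, its Jacobian and the pullbacks of the germs are monomials times units.
\end{enumerate}

\section{Families of plane curves with small cinematic curvature.}

Li \cite{Li} tracks the dependence of local smoothing on the cinematic curvature carefully. For us any polynomial dependence and any gain will do.

\begin{prop}\label{curve}
Let $\phi(u,t)$ be real-valued, with bounded derivatives of every positive order, and put $D=\phi_{uu}\phi_{uut}-\phi_{uuu}\phi_{ut}$. Let $0<\kappa\le1$. Let $c$ be supported in a fixed compact set, with $|\partial^\alpha c|\lesssim\kappa^{-|\alpha|}$, and suppose that $|\phi_{uu}|,|D|\ge\kappa$ on its support. If $\hat f$ is supported where $|\xi_1|\lesssim|\xi_2|\approx\lambda$, then
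\[
F(y,t)=\int f(y_1-u,y_2-\phi(u,t))c(u,t)\,du
\]
satisfies $\|F\|_{L^6(\R^3)}\lesssim\kappa^{-C}\lambda^{-1/6-1/80}\|f\|_6$, with $C$ absolute.
\end{prop}

\begin{proof}
Put $K=\lambda^{1/20}$, $r=K^{-3}$ and $\rho=K^{-4}$. Since $\|F\|_6\lesssim\|f\|_6$, we may assume that $K$ is large and $\kappa\ge K^{-1/10}$. At a cost of $\kappa^{-2}$, we may assume that $c$ is supported in the middle third of a square $J\times I$ of side $\approx\kappa$ on which $|\phi_{uu}|,|D|\ge\kappa/2$.

Next split $c$ smoothly into $O(K^9)$ pieces supported where $|t-t_0|\le K^{-9}$. The sixth powers of the resulting norms add. So it suffices to prove, for one piece,
\begin{equation}\label{goal}
\|F\|_6\lesssim\kappa^{-1}K^{-9/6}\lambda^{-1/6}K^{-1/4}\|f\|_6 .
\end{equation}
Put $s(u)=-\phi_u(u,t_0)$, and define $q$ on $s(J)$ by $q(s(u))=-\phi_t(u,t_0)$. Then $q''=-D/\phi_{uu}^3$, and
\[
|q'|\lesssim\kappa^{-1},\qquad|q''|\gtrsim\kappa,\qquad|q'''|\lesssim\kappa^{-5}.
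\]

\emph{Angular decomposition.} Write $f=\sum_\nu f_\nu$ by a smooth partition of unity into the sectors $|\xi_1/\xi_2-\nu\rho|\le\rho$, $|\xi_2|\approx\lambda$. After a shear and a scaling, the cutoffs become one fixed function. So $\sum\|f_\nu\|_6^6\lesssim\|f\|_6^6$ by \eqref{orth}.

Let $F_\nu$ be formed from $f_\nu$ and the amplitude $c_\nu=c\,\chi((s(u)-\nu\rho)/2\rho)$. On the support of $c-c_\nu$ we have $|\xi_1+\xi_2\phi_u|\gtrsim\lambda\rho$ for $\xi$ in the sector. Integration by parts in $u$ shows that $F-\sum F_\nu$ is \emph{negligible}, meaning that its $L^6$ norm is $O(\lambda^{-N}\|f\|_6)$ for every $N$. We keep only the $\nu$ with $c_\nu\neq0$. For these, $q$ is defined on a $2r$-neighborhood of $\nu\rho$.

For fixed $t$, the operator giving $F_\nu$ has norm $O(\rho/\kappa)$ on $L^\infty$. By van der Corput's lemma it has norm $O((\lambda\kappa)^{-1/2})$ on $L^2$ at our frequencies. Interpolating and integrating in $t$, we get
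\begin{equation}\label{piece}
\|F_\nu\|_6\lesssim\kappa^{-1}K^{-9/6}\lambda^{-1/6}\rho^{2/3}\|f_\nu\|_6 .
\end{equation}

\emph{Fourier support.} We have
\[
\widehat{F_\nu}(\xi,\tau)=\widehat{f_\nu}(\xi)\iint e^{-i(\xi_1u+\xi_2\phi(u,t)+\tau t)}c_\nu(u,t)\,du\,dt .
\]
Put $e=\tau/\xi_2-q(\xi_1/\xi_2)$. On the support of $c_\nu$,
\[
|\xi_1/\xi_2+\phi_u|+|\tau/\xi_2+\phi_t|\ge C^{-1}\kappa|e|-CK^{-9}.
\]
So if $|e|\ge K^{-17/2}$, the gradient of the phase is $\gtrsim K^{11}$. It is also $\gtrsim|\tau|$ when $|\tau|$ is much larger than $\lambda$. The higher derivatives of the phase are $O(K^{20})$, and each derivative of $c_\nu$ costs at most $K^9$. Each integration by parts therefore gains $K^{-2}$. Define $G_\nu$ by $\widehat{G_\nu}=\chi(K^{17/2}e)\widehat{F_\nu}$. Then $F_\nu-G_\nu$ is negligible.

\emph{Decoupling.} Divide the indices into $O(1/r)$ groups, each contained in an interval $[\nu_0,\nu_0+K]$ with $\nu_0$ in the group. Put $s_0=\nu_0\rho$. For one group, use the linear frequency coordinates
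\[
\tilde\xi_1=\frac{\xi_1-s_0\xi_2}{r\lambda},\qquad\tilde\xi_2=\frac{\xi_2}{\lambda},\qquad
\tilde\xi_3=\frac{2\big(\tau-q(s_0)\xi_2-q'(s_0)(\xi_1-s_0\xi_2)\big)}{q''(s_0)r^2\lambda}.
\]
By Taylor's formula, on the support of $\widehat{G_\nu}$,
\[
|\tilde\xi_3/\tilde\xi_2-(\tilde\xi_1/\tilde\xi_2)^2|\lesssim\frac{K^{-17/2}+\kappa^{-5}r^3}{\kappa r^2}\lesssim K^{-12/5}.
\]
Hence (A) applies within each group. We sum the groups by the second inequality in \eqref{orth}, and obtain
\[
\Big\|\sum G_\nu\Big\|_6\lesssim r^{-2/3}K^{1/3+\epsilon}\Big(\sum\|G_\nu\|_6^6\Big)^{1/6}.
\]
Since $r^{-2/3}\rho^{2/3}=K^{-2/3}$, this and \eqref{piece} give \eqref{goal}.
\end{proof}

\section{Maximal functions associated with hypersurfaces of finite cinematic type.}

\subsection{From a small loss to a gain.}

\begin{prop}\label{gain}
Let $S$ be smooth and of finite cinematic type at $x^0$. Suppose that $2\le p_1<\infty$ and $\N_{p_1}\lesssim\lambda^\epsilon$. Then $\M$ is $L^p$-bounded at $x^0$ for all $p>p_1$.
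\end{prop}

\begin{proof}
Let $p_1<p<\infty$. Since $\N_\infty\lesssim1$, we may assume that $p_1>2$. Use coordinates in which $D$ is not flat at $x^0$, and put
\[
G(x',t)=\Phi_{11}(\Phi_{11}\Phi_{11t}-\Phi_{111}\Phi_{1t}).
\]
If $\Phi_{11}$ were flat, $D$ would be flat. So $G(\cdot,1)=\Phi_{11}D$ is not flat at $x^0$. Some directional derivative of $G$ in $x'$, of some order, is then nonzero on a neighborhood of the support of $c^0$. Consequently, for some $\varsigma_0>0$, the sublevel set $\{x':|G(x',t)|\le2\kappa\}$ in this neighborhood has measure $O(\kappa^{\varsigma_0})$, uniformly in $t$.

Split $c^0=c^1+c^2$ with $c^1=c^0\chi(G/\kappa)$. Then $\N_\infty[c^1]\lesssim\kappa^{\varsigma_0}$. On the support of $c^2$, both factors of $G$ are $\gtrsim\kappa$ in modulus. Freeze $x_2,\dots,x_{n-1}$ and apply Proposition \ref{curve} in the variables $(y_1,y_n,t)$. By the theorems of Minkowski and Fubini,
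\[
\|T[c^2]P_\lambda f\|_{L^6(\R^{n+1})}\lesssim\kappa^{-C}\lambda^{-1/6-1/80}\|f\|_6 .
\]
By \eqref{basic}, the $t$-derivative obeys the same bound with an extra factor $\lambda/\kappa$. So \eqref{sob} gives $\N_6[c^2]\lesssim\kappa^{-C}\lambda^{-1/80}$.

Van der Corput's lemma in $x_1$, on intervals of length $\approx\kappa$, and \eqref{Lb} give $\N_2[c^2]\lesssim\kappa^{-C}$. Also $\N_\infty[c^2]\lesssim1$. Interpolate these three bounds, and take $\kappa=\lambda^{-\varsigma}$ with $\varsigma>0$ small. This gives
\[
\N_{p_1}[c^2]+\N_p[c^2]\lesssim\lambda^{-\varsigma}.
\]
By subtraction, $\N_{p_1}[c^1]\lesssim\lambda^\epsilon$. Interpolation with $\N_\infty[c^1]\lesssim\lambda^{-\varsigma\varsigma_0}$ shows that $\N_p[c^1]$ also decays like a power of $\lambda$. Now apply Lemma \ref{global}.
\end{proof}

\subsection{The proof of Theorem \ref{smooth}.}

If $d=2$, van der Corput's lemma gives $|m[c^0]|\lesssim\lambda^{-1/2}$ and $|\partial_tm[c^0]|\lesssim\lambda^{1/2}$. So $\N_2\lesssim1$, and Proposition \ref{gain} applies. Assume from now on that $d\ge3$.

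\smallskip
(a) Choose coordinates with $\nabla\Phi=0$ at $x^0$. Since $\nabla^2\Phi$ also vanishes there, \eqref{VD} gives $\partial_jV(x^0)=(Ae_j)_n$ for $j<n$. As $T_{x^0}S$ is not invariant under $A$, this is nonzero for some $j$. Thus $\partial_j\partial_t\Phi\ne0$ on the support of $c^0$.

Freeze the other variables, and apply H\"ormander's theorem to the phase $\xi_n\Phi$ in $(x_j,t)$, with input function $e^{-i\xi_jx_j}$ on a bounded interval. This gives $\|m[c^0](\xi,\cdot)\|_2\lesssim\lambda^{-1/2}$, and likewise $\|\partial_tm[c^0](\xi,\cdot)\|_2\lesssim\lambda^{1/2}$. By \eqref{La}, $\N_2\lesssim1$, and Proposition \ref{gain} applies.

\smallskip
(b) Up to bounded factors, $|V|$ is the normal velocity and $|\nabla^2\Phi|$ is the norm of the second fundamental form. So the hypothesis does not depend on the coordinates. Since $\delta_t$ is linear and commutes with $A$, it also gives
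\begin{equation}\label{loj}
|\Phi_t(x',t)|\lesssim|\nabla_{x'}^2\Phi(x',t)|^\theta\qquad\text{for $t$ near $1$.}
\end{equation}

Use coordinates in which $D$ is not flat. Then $\partial_1V$ is not flat. So there are a direction $v$ and $k_0\geq1$ with $\partial_v^d\Phi\ne0$ and $\partial_v^{k_0}V\ne0$ at $x^0$. Choose $v_1,\dots,v_L$ close to $v$ such that a quadratic form is determined by its values at these vectors. Put $q_l=\partial_{v_l}^2\Phi(x',t)$, so that $\max_l|q_l|\approx|\nabla^2_{x'}\Phi|$.

In a small convex neighborhood of the base point, $|q_l|\le1$, and the functions $\partial_{v_i}^{d-2}q_l$ and $\partial_{v_i}^{k_0}\Phi_t$ do not vanish. By Rolle's theorem, $q_l$ and $\Phi_t$ have $O(1)$ intervals of monotonicity on every line parallel to some $(v_i,0)$. For a fixed small $\varepsilon>0$, the same holds for $q_l$ on lines parallel to $(v_1,\varepsilon)$.

Let $\lambda=2^j$ and $X_k=\prod_l\chi(2^kq_l)$, so that $X_0=1$. Write
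\[
c^0=c^0X_j+\sum_{0\le k<j}c^0(X_k-X_{k+1}).
\]
Expand each difference into $L$ terms by changing one factor at a time. Let $c$ be the resulting amplitude with indices $k,l$. On its support, $|q_l|\ge2^{-k-1}$, all $|q_i|\le2^{1-k}$, and $|\Phi_t|\lesssim2^{-k\theta}$ by \eqref{loj}.

By piecewise monotonicity, $c$ has variation $O(1)$ on each of the lines above, and $\Phi_tc$ has variation $O(2^{-k\theta})$ on lines parallel to $(v_l,0)$. On such a line, $\{|q_l|\ge2^{-k-1}\}$ consists of $O(1)$ intervals. Van der Corput's lemma gives
\[
|m[c]|\lesssim(\lambda2^{-k})^{-1/2},\qquad|m[\Phi_tc]|\lesssim2^{-k\theta}(\lambda2^{-k})^{-1/2}.
\]
Since $\varepsilon\partial_t=(\partial_{v_1}+\varepsilon\partial_t)-\partial_{v_1}$, we also have $\iint|\partial_tc|\,dx'dt\lesssim1$. These bounds hold for $c=c^0X_j$ and $k=j$ as well, the first two trivially.

From \eqref{Lb}, \eqref{basic} and $\partial_{v_1}^{d-2}q_1\ne0$ we obtain
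\[
\N_2[c]\lesssim2^{k(1-\theta)/2},\qquad\N_\infty[c]\lesssim2^{-k/(d-2)}.
\]
Interpolation gives $\N_{p_1}[c]\lesssim1$ for $p_1=2+(1-\theta)(d-2)$. Summing, $\N_{p_1}\lesssim\log\lambda$, and Proposition \ref{gain} finishes the proof. \qed

\subsection{Analytic hypersurfaces of finite cinematic type.}

\begin{prop}\label{class}
A connected analytic hypersurface that is neither invariant nor exceptional has finite cinematic type at every point.
\end{prop}

\begin{proof}
Such an $S$ does not lie in a hyperplane. Let $\Pi$ be a two-dimensional subspace transversal to $S$ at $x$, and write $x+\Pi$ in affine coordinates $(u,v)$. The sections of $\delta_tS$ by this plane sweep out a surface $v=\phi(u,t)$, with conormal $\mathbf n=(\phi_u,-1,\phi_t)$. The quantity $\phi_{uu}\phi_{uut}-\phi_{uuu}\phi_{ut}$ equals $\pm\det(\mathbf n,\mathbf n_u,\mathbf n_{uu})$. So its vanishing at $x$ and $t=1$ depends only on $x$ and $\Pi$.

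Suppose that $S$ does not have finite cinematic type at $x^0$. By analyticity, this quantity then vanishes for all $x$ near $x^0$ and all $\Pi$ in an open set. Fix graph coordinates, and choose a small ball near $x^0$ on which $V\ne0$ and $\nabla^2\Phi\neq0$.

At a point $x^1$ over this ball, let $Q,C$ be the second and third differentials of $\Phi$, and let $L,B$ be the first and second differentials of $V$. Write $Q(e)=Q(e,e)$, and so on. A shear in $x_n$ leaves these and $V$ unchanged, so we may assume that $\nabla\Phi=0$ at $x^1$.

Parametrize a transversal plane by $x^1+u(e,0)+v(b,1)$. Implicit differentiation gives $\phi_t=\Phi_t/(1-\partial_b\Phi)$. At $u=0$, $t=1$, we find
\begin{align*}
\phi_{uu}&=Q(e),\qquad\phi_{uuu}=C(e)+3Q(e)Q(e,b),\qquad\phi_{ut}=L(e)+VQ(e,b),\\
\phi_{uut}&=B(e)+Q(e)L(b)+2L(e)Q(e,b)+V\big(C(e,e,b)+Q(e)Q(b)+2Q(e,b)^2\big).
\end{align*}
The polynomial $\phi_{uu}\phi_{uut}-\phi_{uuu}\phi_{ut}$ in $(e,b)$ vanishes on an open set, hence identically. Its parts of degree $0,1,2$ in $b$ give
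\begin{gather}
Q(e)B(e)=C(e)L(e),\label{d0}\\
Q(e)\big[Q(e)L(b)-Q(e,b)L(e)\big]+V\big[Q(e)C(e,e,b)-C(e)Q(e,b)\big]=0,\label{d1}\\
VQ(e)\big[Q(e)Q(b)-Q(e,b)^2\big]=0.\label{d2}
\end{gather}

By \eqref{d2}, $Q$ has rank one throughout the ball. Let $b\in\ker Q$ and $Q(e)\ne0$ at $x^1$. Differentiating $\Phi_{ee}\Phi_{bb}-\Phi_{eb}^2=0$ gives $C(b,b,\cdot)=0$. Now differentiate the formula \eqref{VD} for $V$ twice along $b$. Every term contains $Q(b,\cdot)$ or $C(b,b,\cdot)$, so $B(b)=0$.

Replace $e$ by $e+sb$ in \eqref{d0}. The coefficient of $s^2$ gives $C(e,e,b)L(b)=0$. On the other hand, \eqref{d1} gives $Q(e)L(b)+VC(e,e,b)=0$. Hence $L(b)=0$ and $C(\cdot,\cdot,b)=0$.

So every first derivative of $Q$ annihilates $\ker Q$, and is therefore a multiple of $Q$. It follows that $\ker Q$ is constant on the ball. After a linear change of coordinates, $\Phi$ and $V$ depend only on $x_1$.

Now \eqref{d0} says that $(V'/\Phi'')'=0$. Thus $V=X_n-X_1\Phi'$ for a constant vector $X=(X_1,0,\dots,0,X_n)$. This means that $Ax-X\in T_xS$. By analytic continuation, $S$ is a cylinder and $Ax-X\in T_xS$ on all of $S$. So $S-A^{-1}X$ is invariant. Hence $S$ is exceptional, a contradiction.
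\end{proof}

\section{Maximal functions associated with analytic hypersurfaces.}

We now prove the sufficiency part of Theorem \ref{general}. The invariant case is classical.

\begin{lem}\label{inv}
If $S$ is analytic, connected and invariant, then $\M$ is $L^p$-bounded at every point for all $p>1$.
\end{lem}

\begin{proof}
If $S$ lies in a hyperplane, that hyperplane is an $A$-invariant subspace. Then $\M$ is dominated by the nonisotropic Hardy--Littlewood operator acting in this subspace.

Otherwise, choose $t_1>1$ close to $1$. For $1\le t\le t_1$, $\delta_t$ maps the support of $\eta$ into $S$. So $\M f\lesssim\sup_k\widetilde T_{t_1^k}|f|$, where $\widetilde T$ has a larger cutoff. The Fourier transform of this measure has power decay, because $S$ is of finite type \cite[Chapter VIII]{St}. The lacunary maximal function is then bounded for $p>1$ by \cite{DR}.
\end{proof}

For the rest of this section, $S$ is neither invariant nor exceptional. By Proposition \ref{class}, both Proposition \ref{gain} and Theorem \ref{smooth} apply.

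\subsection{Proofs for cases (i) and (ii).}

If a principal curvature is nonzero, use Theorem \ref{smooth}(b) with $d=2$. If the normal is not an eigenvector, use Theorem \ref{smooth}(a). What remains of case (i) is that $H_0$ is an $A$-invariant subspace. Choose coordinates with $H_0=\{x_n=0\}$. Then $(Ax)_n=\alpha x_n$ for some $\alpha$, and $\Phi$ and $\nabla\Phi$ vanish at $x^0$. Apply (E1) to $\Phi$ and to each $\partial_j\Phi$. This gives
\[
|V|\lesssim|\Phi|+|\nabla\Phi|\lesssim|\nabla^2\Phi| .
\]
So Theorem \ref{smooth}(b) applies with $\theta=1$. This proves (i).

From now on we may assume that $H_0$ is drifting and $p>\max\{h,2\}$. If $n=2$, then $h=d$, and we use Theorem \ref{smooth}(b) with $\theta=0$. If $n=3$, then (B) and Lemma \ref{fixed} give $\N_{p_1}\lesssim\lambda^\epsilon$ for $p_1=\max\{h,2\}$, and we use Proposition \ref{gain}. This proves (ii).

\subsection{A decomposition into nondegenerate curves.}

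Let $\mathcal L$ be the $n$-dimensional space of affine functions vanishing at $x^0$. For multi-indices, write $b<b'$ if $b\le b'$ componentwise and $b\ne b'$.

A \emph{monomial chart} is an analytic map $\pi$ from a neighborhood of $0\in\R^{n-1}$ into $S$, with $\pi(0)=x^0$, that has three properties. It is injective off a null set. Its Jacobian is a monomial $w^J$ times a unit. Finally, $\mathcal L$ has a basis $g_1,\dots,g_n$ with
\begin{equation}\label{mono}
g_i\circ\pi=w^{b_i}U_i(w),\qquad U_i(0)=1,\qquad0<b_1<\dots<b_n .
\end{equation}
Every nonzero element of $\mathcal L$ then pulls back, near $0$, to some $w^{b_i}$ times a unit.

\begin{lem}\label{charts}
Let $S$ be connected, analytic and not contained in a hyperplane. Prescribe a neighborhood of $0$ for each monomial chart. If the support of $\eta$ is small enough, then $\eta\,d\sigma$ is a finite sum of images under monomial charts of measures $\eta_\pi(w)|w^J|\,dw$. Each $\eta_\pi$ is smooth and compactly supported in the prescribed neighborhood.
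\end{lem}

\begin{proof}
Apply (E3) to a basis of $\mathcal L$ and to its pairwise differences, and fix a point $P$ over $x^0$. If two functions and their difference are monomials times units, then one of the two divides the other \cite[Lemma 4.7]{BM}. So near $P$ one basis element, which we call $g_1$, divides all the others. Subtract multiples of $g_1$ from the others so that their quotients by $g_1$ vanish at $P$.

Repeat this step at $P$ with the $n-1$ quotients. This time also include the coordinate functions at $P$ among the germs to be resolved, so that the earlier monomials remain monomials times units. After $n$ steps we reach \eqref{mono}.

At each step the fiber over the base point is compact. So a finite smooth partition of unity can be chosen subordinate to any given neighborhoods of the points of the fiber. Doing this from the last step back to the first gives the decomposition.
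\end{proof}

Fix one chart, taken small. Write $w=\rho v$, where $v=2^{-k}\omega$ and $\omega\in S^{n-2}$, and use a dyadic partition of unity in $|w|$. The measure becomes
\begin{equation}\label{rays}
\sum_{k\ge k_0}\int_{S^{n-2}}2^{-k(n-1)}|v^J|\ \nu_v\,d\omega .
\end{equation}
Here $k_0$ is as large as we wish. The measure $\nu_v$ is the image of $\psi_v(\rho)\,d\rho$ under
\[
\rho\mapsto\pi(\rho v)=x^0+B\Delta_v\Gamma_v(\rho),\qquad
\Delta_v=\diag(v^{b_i}),\qquad\Gamma_v(\rho)=\big(\rho^{|b_i|}U_i(\rho v)\big)_{i=1}^n .
\]
The matrix $B$ is fixed and invertible. The functions $\psi_v$ are supported in $[1/2,2]$ and bounded in $C^\infty$.

The integers $|b_i|$ are positive and distinct, so $\Gamma_0$ is nondegenerate for $\rho>0$. The curves $\Gamma_v$ are therefore uniformly nondegenerate for small $v$. Put $\mu_v=|v^{b_n}|$, which is the smallest modulus of a diagonal entry of $\Delta_v$. It is positive for almost all $\omega$.

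The zero set of $g_n$ is either $H_0$ or transversal to $S$ at $x^0$. So $|g_n|^{-1/p}$ is integrable near $x^0$ for $p>\max\{h,2\}$. For these $p$,
\[
\sum_k\int2^{-k(n-1)}|v^J|\,\mu_v^{-1/p}\,d\omega\lesssim\int_{|w|\le2^{-k_0}}|w^J|\,|w^{b_n}|^{-1/p}\,dw<\infty .
\]
The ranges of $p$ in (iii)--(v) are open. So by \eqref{rays} and Proposition \ref{gain}, it is enough to prove that in these ranges the dilates of $\nu_v$ satisfy
\begin{equation}\label{target}
\N_p[\nu_v]\lesssim\mu_v^{-1/p}\log\lambda .
\end{equation}

\subsection{The proof for case (iii).}

We may assume that $|\xi_n|\approx\lambda$; this reduction is made before decomposing the measure. Write $x(\rho)=\pi(\rho v)$. Since $x_n-x_n^0\in\mathcal L$, we have $|\partial_\rho x_n|\approx|v^{b_i}|\ge\mu_v$ for some $i$.

The multiplier is $m=\zeta(t)\int e^{-i\varphi}\psi_v\,d\rho$ with $\varphi=\xi\cdot\delta_tx(\rho)$. Thus
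\[
|\partial_\rho\varphi|\gtrsim\Lambda\,|1+t^{a_1-a_n}G(\rho)|,\qquad
\Lambda=\lambda\mu_v,\qquad G=\frac{\xi'\cdot\partial_\rho x'}{\xi_n\partial_\rho x_n}.
\]
By (E2), $\partial_\rho\varphi$ has $O(1)$ intervals of monotonicity. The first derivative test gives, for every $\alpha>0$,
\[
|m(\xi,t)|\le C\alpha+C\,\big|\{\rho:|1+t^{a_1-a_n}G(\rho)|\le(\alpha\Lambda)^{-1}\}\big| .
\]
Since $a_1\ne a_n$, for each fixed $\rho$ the inequality in braces holds for a set of $t\in[1/2,2]$ of measure $O((\alpha\Lambda)^{-1})$. By the theorems of Fubini and Chebyshev,
\[
|\{t:|m(\xi,t)|>2C\alpha\}|\lesssim\alpha^{-2}\Lambda^{-1}.
\]
As $m$ is bounded, $\|m(\xi,\cdot)\|_2^2\lesssim\Lambda^{-1}\log\lambda$. The same holds for $\lambda^{-1}\partial_tm$, which is an integral of the same form. So $\N_2[\nu_v]^2\lesssim\mu_v^{-1}\log\lambda$ by \eqref{La}. Interpolation with $\N_\infty[\nu_v]\lesssim1$ gives \eqref{target}. \qed

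\subsection{The proof for case (iv).}

By (ii) we may assume that $n\geq3$. If $\hat f$ is supported where $|\xi|\approx\lambda$, then $f\circ(B\Delta_v)$ has Fourier support where $|\xi|\gtrsim\lambda\mu_v$. Apply (C) to $\Gamma_v$, or use the trivial bound if $\lambda\mu_v\lesssim1$. This gives
\[
\|\nu_v*f\|_p\lesssim(\lambda\mu_v)^{-1/p}\|f\|_p .
\]
The same holds with $\nu_v$ replaced by $x_j\nu_v$. The argument for Lemma \ref{fixed} now gives \eqref{target}. \qed

\subsection{The proof for case (v).}

We may assume that $\delta_tx=tx$. Let $n<p<\infty$. For a curve $\Gamma$ and a compact interval $I$, let $C(\Gamma,I)$ be the best constant, over all $X\in\R^n$, in
\[
\Big\|\sup_{1\le t\le2}\int_I|f(\cdot-tX-t\Gamma(\rho))|\,d\rho\Big\|_p\le C(\Gamma,I)(1+|X|)^{1/p}\|f\|_p .
\]

\begin{lem}\label{translate}
If $\Gamma$ is smooth and nondegenerate near $I$, then $C(\Gamma,I)<\infty$.
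\end{lem}

\begin{proof}
We adapt the discretization in \cite{GOS}. Take $\psi\geq0$ with $\psi=1$ on $I$. It suffices to bound $\sup_t|F(y-tX,t)|$, where $F(y,t)=\mathcal A_tf(y)$. Let $R=\lceil1+|X|\rceil$, and first suppose that $\hat f$ is supported in the annulus of (D).

Consider any finite family of dyadic cubes $Q\subset\R^n$ of side $2^{-k}$. For each, choose $(y_Q,t_Q)\in\overline Q\times[1,2]$ maximizing $|F(y-tX,t)|$. Let $Q^*\subset\R^n\times[1,2]$ be a closed dyadic cube of side $2^{-k}$ containing $(y_Q-t_QX,t_Q)$.

If $Q^*$ lies in a given dyadic cube of side $r\ge2^{-k}$, then $y_Q$ lies within $O(r)$ of a fixed segment of length $r|X|$. So this happens for $O(R(2^kr)^n)$ cubes $Q$. List the cubes $Q$ so that those with $Q^*$ in any given dyadic cube are consecutive, and color them cyclically with $R$ colors. For each color, the cubes $Q^*$ have bounded multiplicity, and their union satisfies the hypothesis of (D) with $C_0=O(1)$.

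Each $2^{-k|\alpha|}\partial^\alpha F$ is a finite sum of averages of the kind covered by (D). So Sobolev's inequality on $Q^*$ gives
\[
\sum_Q|Q|\sup_{Q^*}|F|^p\lesssim2^k\sum_{|\alpha|\le n+1}\sum_Q\int_{Q^*}|2^{-k|\alpha|}\partial^\alpha F|^p\lesssim R\,2^{-k\varsigma p}\|f\|_p^p .
\]
For frequencies $|\xi|\le2$, use the same argument with $k=0$ and with Minkowski's inequality in place of (D). Summing the Littlewood--Paley pieces proves the lemma.
\end{proof}

We also need uniformity in the curve, which follows by gluing.

\begin{lem}\label{uniform}
$C(\Gamma_v,[1/2,2])$ is bounded for $v$ in a neighborhood of $0$.
\end{lem}

\begin{proof}
Otherwise, for every large $j$ there is $v_j$ with $|v_j|\le2^{-j^2}$ and $C(\Gamma_{v_j},[1/2,2])\ge4^j$. By subadditivity, $C(\Gamma_{v_j},I_j)\gtrsim2^j$ for some $I_j\subset[1/2,2]$ of length $2^{-j-4}$.

We have $\Gamma_v(s\rho)=\diag(s^{|b_i|})\Gamma_{sv}(\rho)$. Using this with $s\in[1/4,2]$, we may move $I_j$ into $1+2^{-j}[1,5/4]$. This changes $v_j$ and the constant only by bounded factors.

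Let $\chi_0\in C_0^\infty(3/4,3/2)$ equal $1$ on $[1,5/4]$, and put
\[
\Gamma(\rho)=\Gamma_0(\rho)+\sum_{j\ge j_0}\chi_0(2^j(\rho-1))\big(\Gamma_{v_j}(\rho)-\Gamma_0(\rho)\big).
\]
The summands have disjoint supports. The curve $\Gamma$ is smooth, and it is nondegenerate if $j_0$ is large. Since $\Gamma=\Gamma_{v_j}$ on $I_j$, we get $C(\Gamma,[1,2])=\infty$. This contradicts Lemma \ref{translate}.
\end{proof}

Isotropic dilations commute with $B\Delta_v$. Conjugating by this matrix turns the curve carrying $\nu_v$ into $X+\Gamma_v$, where $X=(B\Delta_v)^{-1}x^0$ and $|X|\lesssim\mu_v^{-1}$. Lemma \ref{uniform}, together with its dilate for $1/2\le t\le1$, gives $\N_p[\nu_v]\lesssim\mu_v^{-1/p}$. This proves \eqref{target} and completes the sufficiency part of Theorem \ref{general}. \qed

\section{A counterexample to the Iosevich--Sawyer conjecture.}

We prove Theorem \ref{counter}. Put $K=2nN$, $s=x_1$ and $z_j=x_j-s^j$ for $2\le j\le n-1$. The change of variables $x'\mapsto(s,z)$ preserves measure, and $S$ is the graph of $1+\Psi$, where
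\[
\Psi=(|z|^2-s^{2n})^N+s^K .
\]
Since $N$ is even, $\Psi\approx(|z|^2+s^{2n})^N$. Give $s$ weight $1$ and each $z_j$ weight $n$. Then $\Psi^{-1/p}$ is integrable near $0$ exactly when $K/p<1+n(n-2)$. So $h=K/(n-1)^2$.

We have $n(n-4)-1\le2N\le n(n-4)$. For $n\geq6$ this gives $N\ge n-1$, so $h>2$. It also gives $2(n+N)<(n-1)^2$, which is equivalent to $h<p^*$.

\smallskip
\emph{Integrability.} Let $p>h$, let $H$ be a hyperplane, and let $x\in S\cap H$. If $H$ is transversal at $x$, then $\dist(\cdot,H)^{-1/p}$ is integrable near $x$. Suppose that $H$ is tangent at $x$ and $\nabla^2\Psi(x')\ne0$. Then $\{\dist(\cdot,H)<\varepsilon\}$ has measure $O(\varepsilon^{1/2})$ near $x$, which suffices because $p>2$.

Finally, suppose that $H$ is tangent and $\nabla^2\Psi(x')=0$. On a small ball, (E1) gives $|\Psi|\lesssim|\nabla^2\Psi|$. So $x'=0$ and $H=H_0$, and integrability follows from $p>h$.

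\smallskip
\emph{Unboundedness.} Let $s_0>0$ be small, and put $\varepsilon=s_0^{K+1}$. The Taylor polynomial of degree $n-1$ of $s^K$ at $s_0$ has the form $\sum_{j=0}^{n-1}c_js_0^{K-j}s^j$, with constants $c_j$. Define the affine function
\[
\ell(x')=c_0s_0^K+\sum_{j=1}^{n-1}c_js_0^{K-j}x_j .
\]
For $s\approx s_0$,
\[
\Psi-\ell=(|z|^2-s^{2n})^N+O\big(s_0^{K-n}|s-s_0|^n\big)-\sum_{j=2}^{n-1}c_js_0^{K-j}z_j .
\]
Consider the set
\[
\Omega=\big\{|s-s_0|\le s_0^{1+1/n},\quad\big||z|^2-s^{2n}\big|\le s_0^{2n+1/N}\big\}.
\]
On $\Omega$ we have $|z|\lesssim s_0^n$, so each of the three terms is $O(\varepsilon)$. The $z$-sections of $\Omega$ are shells in $\R^{n-2}$ of radius $\approx s_0^n$ and relative thickness $\approx s_0^{1/N}$. Hence
\[
|\Omega|\approx s_0^{1+1/n}\,s_0^{n(n-2)+1/N}=\varepsilon^{1/p^*}.
\]

Write the hyperplane $x_n=1+\ell(x')$ as $\omega\cdot x=1$. Then $\omega\to e_n$ as $s_0\to0$, and $|1-\omega\cdot x|\lesssim\varepsilon$ on the part of $S$ over $\Omega$. Let $f$ be the characteristic function of $\{|y|<C,\ |\omega\cdot y|<C\varepsilon\}$, with $C$ large.

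If $|y|\le3$ and $t=\omega\cdot y\in[1,2]$, then $\omega\cdot(y-tx)=t(1-\omega\cdot x)$. So $T_tf(y)\gtrsim|\Omega|$, provided that $\eta(x^0)>0$. Therefore
\[
\|\M f\|_p\gtrsim\varepsilon^{1/p^*},\qquad\|f\|_p\approx\varepsilon^{1/p}.
\]
Letting $s_0\to0$ shows that $\M$ is unbounded for $p<p^*$. \qed

\section{Appendix.}

By monotone convergence, a bound for $\M$ on $C_0^\infty$ extends to nonnegative lower semicontinuous functions. All our test functions are of this kind.

\begin{prop}\label{nec}
Let $S$ be connected and analytic, $\eta(x^0)>0$ and $1<p<\infty$. Then $\M$ is unbounded on $L^p$ in each of the following cases:
\begin{enumerate}
\item[(a)] $S$ is not invariant and $p\le n/(n-1)$;
\item[(b)] $(I_p)$ fails;
\item[(c)] $S$ is exceptional.
\end{enumerate}
\end{prop}

\begin{proof}
If $S$ is not invariant, analyticity provides $x^1\in S$ with $\eta(x^1)>0$ and $Ax^1\notin T_{x^1}S$.

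\smallskip
(a) We use Stein's example \cite{St76}. Let $f(y)=|y|^{1-n}/\log(1/|y|)$ for $|y|<1/2$, and $f=0$ elsewhere. Then $f\in L^p$. We have $T_tf(\delta_tx)=\infty$ for $x\in S$ near $x^1$, and the points $\delta_tx$ fill an open set.

\smallskip
(b) This is the argument of \cite{IS}. Here $H_0=\{\omega\cdot x=1\}$ with $A\omega=\alpha\omega$. If $S\subset H_0$, then (c) applies, so assume otherwise. In each chart of Lemma \ref{charts}, $1-\omega\cdot x$ is a monomial $w^b$ times a unit. Since $(I_p)$ fails, $J_l-b_l/p\le-1$ for some chart and some $l$.

Let $g(s)=|s|^{-1/p}/\log(1/|s|)$ for $|s|<1/2$, and $g=0$ elsewhere. Let $f(y)=g(\omega\cdot y)$ on a large ball, and $f=0$ outside it. Then $f\in L^p$. For bounded $y$ with $\omega\cdot y=t^\alpha$ and $1\le t\le2$,
\[
T_tf(y)=\int g\big(t^\alpha(1-\omega\cdot x)\big)\eta\,d\sigma=\infty,
\]
because $\int_0^{1/2}dr/(r\log(1/r))$ diverges. These $y$ form a set of positive measure.

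\smallskip
(c) After a reflection, we may consider averages over $y+\delta_tS$. We first construct two smooth families of hypersurfaces, for $z\in\R^2$ near $0$:
\[
\Sigma_z=\{F(x,z)=0\}\ \text{ near }x^1,\qquad Y_z=\{G(y,z)=0\}\ \text{ near }0 .
\]
They will have the following two properties.
\begin{itemize}
\item If $y\in Y_z$, then $y+\delta_tS$ coincides with $\Sigma_z$ near $x^1$, for some $t$ near $1$.
\item The vectors $\nabla_zF(x^1,0)$ and $\nabla_zG(0,0)$ are linearly independent.
\end{itemize}

If $S\subset\{\omega\cdot x=c\}$, take $t=1+z_1$ and
\[
F=\omega\cdot\delta_t^{-1}x-c-z_2,\qquad G=\omega\cdot\delta_t^{-1}y-z_2 .
\]
The two gradients are $(-\omega\cdot Ax^1,-1)$ and $(0,-1)$, and $\omega\cdot Ax^1\neq0$.

Now suppose that $S-x^*$ is an invariant cylinder. Locally $\delta_tS=S+X(t)$, where $X(t)=\delta_tx^*-x^*$. The vector $X'(1)$ equals $Ax^1$ modulo $T_{x^1}S$, so it is transversal to $S$ at $x^1$. Write $\bar x$ for the class of $x$ in $\R^n/W\cong\R^2$. Let $S$ be given near $x^1$ by $F_0(\bar x)=0$, and the curve $\bar X(t)$ near $0$ by $G_0=0$. Take
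\[
F=F_0(\bar x-z),\qquad G=G_0(z-\bar y).
\]
The second gradient annihilates $\bar X'(1)$ and the first does not. So both properties hold.

We next use the digit form of the Perron tree, as in \cite{Ke}. Write $\Sigma_z$ as a graph $x_n=g(x',z)$, and $Y_z$ as a graph $y_n=\tilde g(y',z)$, in possibly different coordinates. By independence, there is an affine map $v:\R\to\R^2$ such that, at the base points,
\[
\nabla_zg\cdot v(s)=s-\tfrac14,\qquad\nabla_z\tilde g\cdot v(s)=2-s .
\]
For large $N$, let $\varepsilon=4^{-N}$ and $\varrho=\varepsilon2^{-N}$, so that $\varepsilon^2=o(\varrho)$. Let
\[
Z=\Big\{\sum_{k=1}^Ne_k2^{-k}v(k/N):\ e_k\in\{0,1\}\Big\}.
\]

For $x'$ in a small fixed ball $U$, we have $\nabla_zg(x',0)\cdot v(s)=\alpha(s-s_0)$ with $|\alpha|\le2$ and $0\le s_0\le1/2$. Put $k_0=\lfloor Ns_0\rfloor$. The digits with $k>k_0$ contribute $O(2^{-k_0}/N)$. So the numbers $\nabla_zg(x',0)\cdot z$, $z\in Z$, lie in $2^{k_0}$ intervals of that length. By Taylor's formula in $z$, the set
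\[
E=\{x:\ x'\in U,\ |x_n-g(x',\varepsilon z)|<C\varrho\text{ for some }z\in Z\}
\]
has measure $O(\varepsilon/N+2^{N/2}\varrho)=O(\varepsilon/N)$.

For $y'$ in a much smaller fixed ball $U'$, the function $s\mapsto\nabla_z\tilde g(y',0)\cdot v(s)$ is decreasing and at least $1/2$ on $[0,1]$. Looking at the first digit that differs, we see that the $2^N$ numbers $\nabla_z\tilde g(y',0)\cdot z$ are $2^{-N-1}$-separated. So
\[
Y=\{y:\ y'\in U',\ |y_n-\tilde g(y',\varepsilon z)|<\varrho/8\text{ for some }z\in Z\}
\]
has measure $\gtrsim2^N\varrho=\varepsilon$.

Every $y\in Y$ is within $O(\varrho)$ of some $Y_{\varepsilon z}$. If $C$ is large, then for a suitable $t$ the set $E$ contains a piece of $y+\delta_tS$ of $\eta\,d\sigma$-measure $\gtrsim1$. Thus the maximal function of the characteristic function of $E$ is $\gtrsim1$ on $Y$. The norm of $\M$ is therefore $\gtrsim N^{1/p}$ for every large $N$.
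\end{proof}

\begin{thebibliography}{99}
\bibitem{BM} E. Bierstone and P. Milman, Semianalytic and subanalytic sets, Publ. Math. IH\'ES 67 (1988), 5--42.
\bibitem{Bo} J. Bourgain, Averages in the plane over convex curves and maximal operators, J. Analyse Math. 47 (1986), 69--85.
\bibitem{BD} J. Bourgain and C. Demeter, The proof of the $l^2$ decoupling conjecture, Ann. of Math. 182 (2015), 351--389.
\bibitem{BIM} S. Buschenhenke, I. A. Ikromov and D. M\"uller, Estimates for maximal functions associated to hypersurfaces in $\R^3$ with height $h<2$: Part II, arXiv:2209.07352.
\bibitem{BLMW} S. Buschenhenke, W. Li, D. M\"uller and H. Wang, $L^p$-estimates for maximal averages along mixed homogeneous hypersurfaces in $\R^3$, arXiv:2608.22012.
\bibitem{DR} J. Duoandikoetxea and J. L. Rubio de Francia, Maximal and singular integral operators via Fourier transform estimates, Invent. Math. 84 (1986), 541--561.
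\bibitem{GOS} S. Gan, C. Oh and J. Shin, Sharp helical maximal estimates in all dimensions, arXiv:2610.37250.
\bibitem{G1} M. Greenblatt, Smooth and singular maximal averages over 2D hypersurfaces and associated Radon transforms, Adv. Math. 377 (2021); arXiv:1703.00637.
\bibitem{G2} M. Greenblatt, Fourier transforms of indicator functions, lattice point discrepancy, and the stability of integrals, arXiv:1810.10507.
\bibitem{Gr} A. Greenleaf, Principal curvature and harmonic analysis, Indiana Univ. Math. J. 30 (1981), 519--537.
\bibitem{H} H. Hironaka, Resolution of singularities of an algebraic variety over a field of characteristic zero, Ann. of Math. 79 (1964), 109--326.
\bibitem{IKM} I. A. Ikromov, M. Kempe and D. M\"uller, Estimates for maximal functions associated with hypersurfaces in $\R^3$ and related problems of harmonic analysis, Acta Math. 204 (2010), 151--271.
\bibitem{IT} I. A. Ikromov and G. Toshpulatov, Sharp estimates for the Fourier transform of surface-carried measures and maximal operators associated with hypersurfaces in $\R^4$ with vanishing Gaussian curvature, arXiv:2602.18163.
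\bibitem{I} A. Iosevich, Maximal operators associated to families of flat curves in the plane, Duke Math. J. 76 (1994), 633--644.
\bibitem{IS} A. Iosevich and E. Sawyer, Maximal averages over surfaces, Adv. Math. 132 (1997), 46--119.
\bibitem{Ke} U. Keich, On $L^p$ bounds for Kakeya maximal functions and the Minkowski dimension in $\R^2$, Bull. London Math. Soc. 31 (1999), 213--221.
\bibitem{KLO} H. Ko, S. Lee and S. Oh, Sharp smoothing properties of averages over curves, Forum Math. Pi 11 (2023); arXiv:2105.01628.
\bibitem{Li} W. Li, Maximal functions associated with nonisotropic dilations of hypersurfaces in $\R^3$, J. Math. Pures Appl. 113 (2018), 70--140; arXiv:1602.08241.
\bibitem{LW} W. Li and H. Wang, $L^p\to L^q$ estimates for maximal functions associated with nonisotropic dilations of hypersurfaces in $\R^3$, arXiv:2006.14379.
\bibitem{MSS} G. Mockenhaupt, A. Seeger and C. D. Sogge, Local smoothing of Fourier integral operators and Carleson--Sj\"olin estimates, J. Amer. Math. Soc. 6 (1993), 65--130.
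\bibitem{Oh} S. Oh, Maximal estimates for averages over degenerate hypersurfaces, preprint.
\bibitem{PS} M. Pramanik and A. Seeger, $L^p$ regularity of averages over curves and bounds for associated maximal operators, Amer. J. Math. 129 (2007), 61--103.
\bibitem{So} C. D. Sogge, Maximal operators associated to hypersurfaces with one nonvanishing principal curvature, in Fourier Analysis and Partial Differential Equations, CRC Press, 1995.
\bibitem{SS} C. D. Sogge and E. M. Stein, Averages of functions over hypersurfaces in $\R^n$, Invent. Math. 82 (1985), 543--556.
\bibitem{St76} E. M. Stein, Maximal functions. I. Spherical means, Proc. Nat. Acad. Sci. U.S.A. 73 (1976), 2174--2175.
\bibitem{St} E. M. Stein, Harmonic Analysis, Princeton University Press, 1993.
\bibitem{V} A. N. Varchenko, Newton polyhedra and estimation of oscillating integrals, Funct. Anal. Appl. 10 (1976), 175--196.
\bibitem{W} T. Wolff, Local smoothing type estimates on $L^p$ for large $p$, Geom. Funct. Anal. 10 (2000), 1237--1288.
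\bibitem{Z} E. Zimmermann, On $L^p$-estimates for maximal averages over hypersurfaces not satisfying the transversality condition, doctoral thesis, Kiel, 2014.
\end{thebibliography}

\end{document}
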